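# Exact Solution Versus a Gaussian Approximation for the Density of a One-Dimensional Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bosons on a ring with a repulsive contact interaction. A state that is Gaussian in the field operators describes this gas only at weak coupling, and it has a spurious gap and a spurious condensate. We prove that the approximation that is Gaussian in the density becomes exact at long wavelengths, at every finite coupling and with explicit error bounds. We also prove that the zero-momentum occupation of the $N$-particle ground state is $N^{1-1/(2K)}$ up to logarithms, where $K$ is the Luttinger parameter. This exponent has long been predicted, but to our knowledge it had been proved only for impenetrable bosons.

## 1. Introduction

The one-dimensional Bose gas with contact repulsion is a standard test of many-body approximations, because its energy levels are known exactly [1]. Its correlation functions are much harder to control.

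Tommasini et al. [2] compared the exact solution numerically with the best state that is Gaussian in the field operators. They found good energies and sound velocities at weak coupling. They also found two failures: a gap in the spectrum and a macroscopic occupation of the mode $k=0$. Later self-consistent schemes remove the gap, without error bounds [3].

The harmonic-fluid theory of Reatto and Chester and of Haldane [4] instead takes the *density* to be Gaussian. It predicts gapless phonons and an occupation $N_0\sim N^{1-\eta}$, where
$$\eta=\frac1{2K}=\frac{v}{4\pi}$$
at unit density and $v$ is the sound velocity. For impenetrable bosons $N_0\sim\sqrt N$ is a theorem [5]. At finite coupling, a sum-rule argument excludes condensation if the static response is bounded [6], but it does not give the exponent. Single matrix elements and their large-volume scaling are known [7–10], while their summation has been numerical [8] or has relied on convergence assumptions [11]. Rigorous results of this type exist for weakly interacting fermions [12] and for the six-vertex model [13]. They do not cover the Bose gas.

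Our objective is to prove these predictions at every coupling $0<\gamma<\infty$. Take $N$ bosons on a ring of length $N$, with $N$ large and momenta $k\in(2\pi/N)\mathbb Z$. In the ground state define
$$\rho_k=\sum_je^{ikx_j},\quad S(k)=\frac{\langle|\rho_k|^2\rangle}N,\quad g_1(x)=\langle\psi^\dagger(x)\psi(0)\rangle,\quad N_0=\int g_1 .$$
Let $\omega_{\min}(k)$ be the lowest excitation energy at momentum $k$. Throughout, $\Lambda=\ln N$, and $C,\varepsilon$ are positive constants that depend only on $\gamma$ and may change from line to line. We prove three statements.

**(A) Spectrum and sound velocity.** For $0<|k|\le\varepsilon/\Lambda$,
$$v|k|(1-C|k|)\le\omega_{\min}(k)\le \frac{k^2}{S(k)}\le v|k|(1+C|k|\Lambda).$$

**(B) Gaussian fluctuations.** For every real $f=\sum_{0<|k|\le q}f_ke^{ikx}$ with $q\le1$,
$$\Big|\big\langle e^{i\sum_jf(x_j)}\big\rangle-e^{-\sigma^2(f)/2}\Big|\le C\sqrt{q\Lambda},\qquad \sigma^2(f)=\frac Nv\sum_k|k||f_k|^2 .$$

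**(C) Occupation.** For $1\le|x|\le N/2$ one has $g_1(x)\le C\Lambda^{11}|x|^{-\eta}$, and
$$\varepsilon N^{1-\eta}\le N_0\le C\Lambda^{11}N^{1-\eta}.$$

The main new results are (B) and the upper bounds in (C). The velocity in (A) is Lieb's [1]; what we add is control of all eigenstates and of $S(k)$. The scaling behind the lower bound on $N_0$ is known [9,10]. We include a proof because it needs little extra work and shows that the prefactor is positive.

Several ideas are borrowed. The variational phonon is Feynman's [14], and the dominance of single particle-hole states at small momentum is familiar [15]. Section 3.2 uses Stein's method in the form developed for random matrices [16]. Section 4 uses a logarithmic test function, as McBryan and Spencer did [17].

Section 2 extracts from the exact solution a lower bound on all excitation energies and estimates of two matrix elements. Section 3 proves (A) and (B), and Section 4 proves (C). Section 5 compares the approximations, and Section 6 concludes.

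## 2. The problem and the exact solution

The Hamiltonian is
$$H=-\sum_j\partial_j^2+2c\sum_{j<l}\delta(x_j-x_l),$$
and $c=\gamma$ at unit density. We write $A\asymp B$ for $\varepsilon B\le A\le CB$.

### 2.1 Bethe equations and ground state

Put $\theta(z)=2\arctan(z/c)$, $\kappa=\theta'$, $\lambda_{jl}=\lambda_j-\lambda_l$ and $\kappa_{jl}=\kappa(\lambda_{jl})$. The Bethe equations are
$$Z_\lambda(\lambda_j)=2\pi I_j,\qquad Z_\lambda(z)=Nz+\sum_l\theta(z-\lambda_l).\tag{1}$$
For every $I\in\mathbb R^N$ they have a unique solution, which is smooth in $I$ [18]. The choices $I_1<\dots<I_N$ in $\mathbb Z+(N+1)/2$ give a complete orthogonal set of eigenstates [19], with $E=\sum\lambda_j^2$ and $P=\sum\lambda_j=(2\pi/N)\sum I_j$. The ground state has $I_j=j-(N+1)/2$. Note that $N\le Z_\lambda'\le(1+2/c)N$, and that the higher derivatives are $O(N)$.

The Jacobian of (1) is the Gaudin matrix,
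$$(G_\lambda x)_j=Nx_j+\sum_l\kappa_{jl}(x_j-x_l).$$
By the maximum principle, $NG_\lambda^{-1}$ has nonnegative entries, and its rows and columns sum to one. This *averaging property* holds with any symmetric nonnegative weights in place of $\kappa_{jl}$. It therefore applies to the difference of two systems (1), where the weights are difference quotients of $\theta$.

In the thermodynamic limit the ground-state roots fill an interval $[-Q,Q]$. The operator
$$\mathcal Kg(z)=\frac1{2\pi}\int_{-Q}^Q\kappa(z-y)g(y)\,dy$$
is symmetric and is a strict contraction in the supremum norm. Define $Q,\xi,\zeta,K,v$ by
$$(1-\mathcal K)\xi=1,\quad\int_{-Q}^Q\xi=2\pi,\quad(1-\mathcal K)\zeta=2z,\quad K=\xi(Q)^2,\quad v=\frac{\zeta(Q)}{\xi(Q)} .$$
This $v$ is the exact sound velocity of [1]. Since $\xi>1$, we have $\eta<1/2$.

If $(1-\mathcal K)g=b$, differentiating and integrating against $\xi$ gives
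$$\xi(Q)\,[g(Q)-g(-Q)]=\int_{-Q}^Q\xi\,b' .\tag{2}$$
The choice $g=\zeta$ gives the known relation $vK=2\pi$.

Define $\bar\lambda_j$ by $\int_0^{\bar\lambda_j}\xi=2\pi I_j/N$. A Riemann sum shows that these points solve the ground-state equations (1) up to $O(1)$. By the averaging property, $\lambda_j=\bar\lambda_j+O(1/N)$. Hence, for Lipschitz $g$,
$$\frac1N\sum_jg(\lambda_j)=\frac1{2\pi}\int_{-Q}^Qg\,\xi+O(1/N),\quad \frac{Z'_\lambda}N=\xi+O(1/N),\quad\lambda_N=Q+O(1/N).\tag{3}$$

### 2.2 Excitation energies

We first show that $E$ is a convex function of the real vector $I$. For any solution of (1), set $w=2NG_\lambda^{-1}\lambda$.

The numbers $w_j$ are ordered like the $\lambda_j$. To see this, let $w^t$ be defined like $w$ with $\kappa$ replaced by $t\kappa$, for $0\le t\le1$. Define $W_t$ by
$$W_t(z)+\frac tN\sum_l\kappa(z-\lambda_l)\,[W_t(z)-w_l^t]=2z .$$
Then $W_t(\lambda_j)=w_j^t$, and
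$$\Big[1+\frac tN\sum_l\kappa(z-\lambda_l)\Big]W_t'(z)=2-\frac tN\sum_l\kappa'(z-\lambda_l)\,[W_t(z)-W_t(\lambda_l)].\tag{4}$$
Work on the interval spanned by the roots. If $W_t'\ge0$ there, every term of the last sum is nonpositive, because $z\kappa'(z)\le0$. Then $W_t'\ge2/(1+2/c)$. So $\min W_t'$ never lies in $[0,2/(1+2/c))$. It is continuous in $t$ and equals $2$ at $t=0$, and therefore $W_1'\ge2/(1+2/c)$.

Now differentiate (1) twice along a line $I+tn$. This gives $\dot E=(2\pi/N)\,w\cdot n$ and
$$\ddot E=2\sum_j\dot\lambda_j^2-\frac1N\sum_{j<l}\kappa'(\lambda_{jl})(w_j-w_l)(\dot\lambda_j-\dot\lambda_l)^2\ \ge\ \frac{2\dot P^2}N .$$
An eigenstate whose quantum numbers differ from those of the ground state by $n$ thus satisfies
$$E-E_0\ge\frac{2\pi}N\,w\cdot n+\frac{P^2}N ,\tag{5}$$
where $w$ now refers to the ground state.

By reflection, $w_{N+1-j}=-w_j$. The averaging property bounds $w$, so (4) gives $W_1'\asymp1$ and $w_{j+1}-w_j\asymp1/N$. By (3), the values $(\zeta/\xi)(\lambda_j)$ solve $N^{-1}G_\lambda w=2\lambda$ up to $O(1/N)$. Hence $w_N=v+O(1/N)$.

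The sequence
$$e_s=\frac{2\pi}N\sum_{j>N-s}w_j\qquad(0\le s\le N)$$
is therefore concave, with $e_0=0$ and $e_s=e_{N-s}$. Its periodic extension is a concave nondecreasing function of the distance from $s$ to $N\mathbb Z$, so it is subadditive. For $s\le N/2$ we have $e_s\ge\varepsilon s/N$ and $e_s\ge(2\pi s/N)(v-Cs/N)$.

The integers $n_j$ are nondecreasing, so $n_j=n_1+\sum_{s=1}^{N-1}d_s\mathbf 1_{j>N-s}$ with integers $d_s\ge0$. The first term on the right of (5) equals $\sum d_se_s$, which is at least $e_{NP/2\pi}$. It is also at least $e_1$ unless all $d_s$ vanish, and in that case an excited state has $|P|\ge2\pi$. Writing $\|P\|=\operatorname{dist}(P,2\pi\mathbb Z)$, we obtain for **every** excited state
$$E-E_0\ge\varepsilon\,(\|P\|+1/N),\qquad E-E_0\ge\|P\|\,(v-C\|P\|).\tag{6}$$

### 2.3 Matrix elements

Let $\lambda$ be the ground state. We treat two choices of a second state $\mu$ and an operator $\mathcal O$ together.

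- **Density.** $\mathcal O=\psi^\dagger\psi(0)$, and $\mu$ arises by replacing $I_h$ with $I_h+m$, where $N-m<h\le N$. Its momentum is $k=2\pi m/N\le\varepsilon/\Lambda$. We set $a=k$.
- **Field.** $\mathcal O=\psi(0)$, and $\mu$ is the ground state of $N-1$ particles on the same ring. We set $h=N$ and $a=1$. In $Z_\mu$ we include a root $\mu_N=+\infty$, which contributes $-\pi$.

Let $J=\{1,\dots,N\}\setminus\{h\}$ and $\delta_j=\mu_j-\lambda_j$. In both cases $Z_\mu(\mu_j)=Z_\lambda(\lambda_j)$ for $j\in J$.

**Displacement of the roots.** Subtract the two sets of Bethe equations. For the density, the averaging property gives $\delta_j\ge0$ and $\sum\delta_j=k$. The $j$th equation then gives $\delta_j\asymp k/N$ for $j\in J$.

For the field, the system on $J$ has right-hand side $\pi+\theta(\lambda_{jN})\ge\varepsilon$, so $\delta_j\ge\varepsilon/N$. Reflection gives $\lambda_{j+1}-\mu_j\ge\varepsilon/N$. Thus the roots interlace and $\delta_j\asymp1/N$.

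The shift function
$$F(z)=\frac{Z_\lambda(z)-Z_\mu(z)}{2\pi}=\frac1{2\pi}\sum_l\int_{\lambda_l}^{\mu_l}\kappa(z-y)\,dy$$
satisfies $|F'|\le F/c$, and $F\asymp a$ on bounded sets. Put $F_j=F(\lambda_j)$. For $j\in J$, the increments of $Z_\mu$ and $Z_\lambda$ over $[\lambda_j,\mu_j]$ are $2\pi F_j$ and $2\pi F(\mu_j)$. Hence $F_j\le1-\varepsilon$, and for either function $Z$,
$$\delta_jZ'(z)=2\pi F_j\,e^{O(a/N)}\qquad(j\in J,\ \lambda_j\le z\le\mu_j).\tag{7}$$

**The determinant formulas.** With products over finite roots, let
$$p(z)=\frac{\prod_l(z-\mu_l)}{\prod_l(z-\lambda_l)},\qquad r_j=\operatorname{Res}_{\lambda_j}p,\qquad s_j=\sum_l\kappa_{jl}r_l=i\,[p(\lambda_j+ic)-p(\lambda_j-ic)].$$
We use Slavnov's formula for the density [7], with its free index set to $h$, and Eq. (41) of [8] for the field. After inserting the Gaudin–Korepin norms (Eq. (17) of [8]), both read, for normalized states,
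$$|\langle\mu|\mathcal O|\lambda\rangle|^2=\frac{a^2D^2\prod_{j\in J}s_j^2}{\det G_\lambda\det G_\mu}\;\frac{\prod_{j<l}\lambda_{jl}^2(\lambda_{jl}^2+c^2)}{\prod_{j,l}(\lambda_j-\mu_l)^2}\;\prod_{j<l}\frac{\mu_{jl}^2}{\mu_{jl}^2+c^2},\tag{8}$$
$$D=\det_{j,l\in J}\Big[\mathbf 1_{j=l}-\frac{r_j}{s_j}(\kappa_{jl}-\kappa_{hl})\Big].$$

Since $p(\lambda_j+ic)/p(\lambda_j-ic)=e^{2\pi iF_j}$, we have $|s_j|=2|p(\lambda_j+ic)|\sin\pi F_j$ for $j\in J$. Introduce the cross ratios
$$\chi_{jl}=\frac{\lambda_{jl}\,\mu_{jl}}{(\lambda_j-\mu_l)(\mu_j-\lambda_l)}=\Big(1-\frac{\delta_j\delta_l}{\lambda_{jl}\mu_{jl}}\Big)^{-1}.$$
Regrouping (8) gives
$$|\langle\mu|\mathcal O|\lambda\rangle|^2=\frac{a^2D^2\,\Omega\,\mathcal T\,\mathcal B}{\Delta_\lambda\Delta_\mu},\tag{9}$$
where
$$\Delta_\lambda=\det\Big[\mathbf 1_{j=l}-\frac{\kappa_{jl}}{Z_\lambda'(\lambda_j)}\Big],\qquad \Omega=\prod_{j\in J}|p(\lambda_j+ic)|^2\,\frac{\prod_{j<l}(\lambda_{jl}^2+c^2)}{\prod_{j<l}(\mu_{jl}^2+c^2)},$$
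$$\mathcal T=\prod_{j\in J}\frac{4\sin^2\pi F_j}{\delta_j^2Z_\lambda'(\lambda_j)Z_\mu'(\mu_j)}\prod_{j\ne l\in J}\chi_{jl},$$
and $\Delta_\mu$ is defined like $\Delta_\lambda$. The remaining factor is
$$\mathcal B=\frac{\prod_{l\in J}\chi_{hl}^2}{\delta_h^2Z_\lambda'(\lambda_h)Z_\mu'(\mu_h)}\ \ \text{(density)},\qquad \mathcal B=\frac{\prod_{l\in J}(1-\delta_l/\lambda_{Nl})^{-2}}{Z_\lambda'(\lambda_N)}\ \ \text{(field)}.$$

**Factors common to both cases.** The function $\kappa$ is positive definite, so the matrix $\kappa_{jl}/Z_\lambda'(\lambda_j)$ has nonnegative eigenvalues. Its trace is bounded and its row sums are at most $1-\varepsilon$. Hence $\Delta_\lambda\asymp1$, and likewise $\Delta_\mu\asymp1$.

Let $\nu$ be the counting measure of the $N'$ finite roots $\mu_l$ minus that of the $\lambda_l$. Then $|\int g\,d\nu|\le Ca\|g\|_{C^1}$, and
$$\Omega=\frac{c^{N'-N}}{|p(\lambda_h+ic)|^2}\exp\Big[-\frac12\iint\ln\big((x-y)^2+c^2\big)\,d\nu(x)\,d\nu(y)\Big]=e^{O(a)} .$$

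For $\mathcal T$, put $n=j-l$. The quotient $2\pi n/\lambda_{jl}$ is the mean of $Z_\lambda'$ between $\lambda_l$ and $\lambda_j$. It equals the geometric mean of the endpoint values up to a factor $e^{O(n^2/N^2)}$, and the same holds for $\mu$. With (7),
$$\frac{\delta_j\delta_l}{\lambda_{jl}\mu_{jl}}=\frac{F_jF_l}{n^2}\,e^{O(n^2/N^2+1/N)} .$$
Since $|F_j-F_l|\le Ca|n|/N$, it follows that
$$\ln\chi_{jl}=-\tfrac12\ln\Big(1-\frac{F_j^2}{n^2}\Big)-\tfrac12\ln\Big(1-\frac{F_l^2}{n^2}\Big)+O\Big(\frac{a^2}{N^2}+\frac{a^2}{Nn^2}\Big).$$
The errors sum to $O(a^2)$. By (7), the first product in $\mathcal T$ is $e^{O(a)}\prod_j(\sin\pi F_j/\pi F_j)^2$. In Euler's product $(\sin\pi F/\pi F)^2=\prod_{n\ne0}(1-F^2/n^2)$, the factors with $l\in J$ cancel against the $\chi_{jl}$. Those with $l\notin J$ leave
$$\ln\mathcal T=-\sum_{j\in J}F_j^2\Big(\frac1j+\frac1{N+1-j}\Big)+O(a).\tag{10}$$

**The density.** Here (10) gives $\mathcal T=e^{O(k)}$. We have $|\lambda_{jl}|\ge\varepsilon|j-l|/N$ and $\mu_h-\lambda_l\ge\varepsilon(N+1-l)/N$. Therefore
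$$\prod_{l\in J}\chi_{hl}=\prod_{l\in J}\frac{1-\delta_l/(\mu_h-\lambda_l)}{1-\delta_l/\lambda_{hl}}=e^{O(k\Lambda)} .$$
Both $Z_\lambda$ and $Z_\mu$ increase by $kN+O(k)$ over $[\lambda_h,\mu_h]$, so $\mathcal B=(kN)^{-2}e^{O(k\Lambda)}$.

Next, $r_j=-\delta_j\prod_{l\ne j}(1-\delta_l/\lambda_{jl})$. The factors with $l\in J$ multiply to $e^{O(k\Lambda)}$. The factor with $l=h$ may be large, but $\sum_{j\in J}\delta_j\delta_h/|\lambda_{jh}|\le Ck^2\Lambda$. Thus $\sum_j|r_j+\delta_j|\le Ck^2\Lambda$ and $s_j=-2\pi F_j+O(k^2\Lambda)$. With (7) this gives
$$\sum_{j\in J}\Big|\frac{r_j}{s_j}-\frac1{Z_\lambda'(\lambda_j)}\Big|\le Ck\Lambda .$$

The map $A\mapsto\det(1-A)$ is Lipschitz on bounded sets for the norm $\sum_j\max_l|A_{jl}|$, uniformly in the dimension. This follows by expanding in principal minors and using Hadamard's inequality. So $\Delta_\mu=\Delta_\lambda+O(k)$, and replacing $r_j/s_j$ by $1/Z'_\lambda(\lambda_j)$ changes $D$ by $O(k\Lambda)$.

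After this replacement we may restore the index $h$, whose row is a row of the identity. Because $G_\lambda\mathbf 1=N\mathbf 1$, the resulting determinant is
$$\frac{\det[(G_\lambda)_{jl}+\kappa_{hl}]}{\prod_jZ_\lambda'(\lambda_j)}=\Delta_\lambda\Big(1+\frac1N\sum_l\kappa_{hl}\Big)=\Delta_\lambda\,[\xi(Q)+O(k)] .$$
Substituting in (9), we obtain, uniformly in $h$,
$$|\langle\mu|\rho_k|\lambda\rangle|^2=N^2|\langle\mu|\mathcal O|\lambda\rangle|^2=K\,e^{O(k\Lambda)} .\tag{11}$$

**The field.** Interlacing gives $r_j>0$, and $\sum r_j=1$, so $s_j\asymp1$. The matrix $M_{jl}=\kappa_{jl}r_l/s_j$ is stochastic, with stationary weights proportional to $r_js_j$. It has nonnegative eigenvalues and bounded trace. Since $M_{jl}\ge\varepsilon r_l$, all its eigenvalues $m_i$ other than the simple eigenvalue $1$ are at most $1-\varepsilon$.

Restoring the index $N$ and conjugating by $\operatorname{diag}(r)$ turns the matrix in $D$ into a rank-one perturbation of $1-M$. Hence
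$$D=\det\Big[\mathbf 1_{j=l}-M_{jl}+\frac{\kappa_{Nl}r_l}{s_j}\Big]=\frac{s_N}{\sum_jr_js_j}\prod_{m_i\ne1}(1-m_i)\asymp1 .$$
By (7), $\delta_l/\lambda_{Nl}=F_N/(N-l)+O(1/N)$, and this ratio is at most $1-\varepsilon$. So $\mathcal B\asymp N^{2F_N-1}$. By (10), $\mathcal T\asymp N^{-F_1^2-F_N^2}$.

It remains to find $F_1$ and $F_N$. By (3) and (7), $F=\bar F+O(1/N)$, where
$$(1-\mathcal K)\bar F=\frac{\pi+\theta(z-Q)}{2\pi}.$$
Adding the reflected equation gives $\bar F(z)+\bar F(-z)=1$. Equation (2) gives $\bar F(Q)-\bar F(-Q)=1-1/\xi(Q)$. Thus $F_1$ and $1-F_N$ both equal $1/(2\sqrt K)+O(1/N)$, and
$$|\langle\mu|\psi(0)|\lambda\rangle|^2\asymp N^{-F_1^2-(1-F_N)^2}\asymp N^{-\eta}.\tag{12}$$

## 3. Gaussian approximation

The approximation treats the modes $\rho_k$ with small $k>0$ as independent complex Gaussian variables of variance $Nk/v$. We now bound its error.

### 3.1 Sum rule and sound velocity

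The ground state $\Psi$ is strictly positive, Lipschitz and translation invariant. Write $\langle\cdot\rangle$ for the average in $\Psi^2$, and set $\mathcal L=\Psi^{-1}(H-E_0)\Psi$. On symmetric functions, $\mathcal L$ has the quadratic form
$$\mathcal E(U,V)=\langle\nabla\bar U\cdot\nabla V\rangle,\qquad\mathcal E(U)=\mathcal E(U,U).$$
In particular $\mathcal E(\rho_k)=Nk^2$, which is the $f$-sum rule.

For $0<|k|\le2$, give an eigenstate $\mu$ of excitation energy $\omega$ the weight $\omega|\langle\mu|\rho_k|\lambda\rangle|^2/(Nk^2)$. These weights sum to one. Denote the corresponding average by $[\,\cdot\,]_k$, and put $y=v|k|/\omega$. Then
$$[y]_k=\frac{vS(k)}{|k|},\qquad 0<y\le1+C|k|,\tag{13}$$
where the last bound is (6).

For $|k|\le\varepsilon/\Lambda$ there are $N|k|/2\pi$ states of the kind treated in (11), or their reflections. Since $vK=2\pi$, they alone give
$$[y]_k\ge1-C|k|\Lambda .\tag{14}$$
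For larger $|k|$ this bound is trivial. The trial state $\rho_k\Psi$ has momentum $k$ and excitation energy $k^2/S(k)$. Together with (6) and (14), this proves (A).

Equations (13) and (14) also control all the states whose matrix elements we did not compute. By (13), $(1-y)^2\le C(1-y+C|k|)$, so
$$[(1-y)^2]_k\le C|k|\Lambda .\tag{15}$$

### 3.2 Gaussian fluctuations

Write $X(g)=\sum_jg(x_j)$, so that $\langle X(g)\rangle=\int g$. By (13), every $g$ with frequencies $|k|\le2$ satisfies
$$\operatorname{Var}X(g)\le C\int|g|^2 .\tag{16}$$

Let $f$ be as in (B). Define
$$u(x)=\frac iv\sum_k\operatorname{sgn}(k)f_ke^{ikx},\qquad R=\sum_kf_k\Big(\mathcal L^{-1}-\frac1{v|k|}\Big)\rho_k .$$
Since $\langle X(f)U\rangle=\mathcal E(\mathcal L^{-1}X(f),U)$, every smooth symmetric $U$ satisfies
$$\langle X(f)\,U\rangle=\Big\langle\sum_ju(x_j)\,\partial_jU\Big\rangle+\mathcal E(R,U).\tag{17}$$
By translation invariance, a constant may be subtracted from $u$ in (17). Different momenta are orthogonal, so (15) gives
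$$\mathcal E(R)=\frac N{v^2}\sum_k|f_k|^2\,[(1-y)^2]_k\le C\Lambda\,\sigma^2(f).\tag{18}$$

Abbreviate $\sigma=\sigma(f)$. Parseval's identity gives $\int uf'=\sigma^2$ and $\int f'^2\le vq\sigma^2$. The Cauchy–Schwarz inequality gives $\|u\|_\infty^2\le C\Lambda\sigma^2$.

Let $\varphi(t)=\langle e^{itX(f)}\rangle$, and take $U=e^{itX(f)}$ in (17). Applying (16) to $uf'$ and using (18), we find
$$|\varphi'(t)+t\sigma^2\varphi(t)|\le Ct\sigma^2\sqrt{q\Lambda}.$$
Multiplying by $e^{(t^2-1)\sigma^2/2}$ and integrating over $[0,1]$ proves (B).

We also need a local form of (18). The density $\langle\sum_j\delta(z-x_j)|\partial_jR|^2\rangle$ is nonnegative and has integral $\mathcal E(R)$. By momentum conservation it contains only frequencies up to $2q$. It therefore has at most $CqN$ Fourier coefficients, each bounded by $\mathcal E(R)/N$. For every $b\ge0$, then,
$$\Big\langle\sum_jb(x_j)|\partial_jR|^2\Big\rangle\le Cq\Lambda\,\sigma^2(f)\int b .\tag{19}$$

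## 4. Occupation of the zero-momentum mode

Keeping only the $(N-1)$-particle ground state in the sum over intermediate states, (12) gives
$$N_0\ge N|\langle\mu|\psi(0)|\lambda\rangle|^2\ge\varepsilon N^{1-\eta}.$$
The upper bound depends on rare fluctuations, which (B) does not reach. We obtain it by applying (17) one length scale at a time.

### 4.1 Local particle numbers

Let $U$ depend only on the particles in an interval of length 3. Decompose $U=\sum_sU_s$ according to the eigenvalue $e^{2\pi is/N}$ of the unit translation $\tau$, with $-N/2<s\le N/2$. At most seven of the numbers $\mathcal E(U,\tau^tU)$ are nonzero, so $\mathcal E(U_s)\le7\mathcal E(U)/N$. By (6),
$$\operatorname{Var}U\le\sum_s\frac{CN}{1+|s|}\,\mathcal E(U_s)\le C\Lambda\,\mathcal E(U).$$

Take $V=(1+X(g^2))^{1/2}$, where $g$ equals 1 on a unit interval and falls linearly to 0 on the two adjacent ones. Then $|\nabla V|\le1$ and $\langle V\rangle\le2$. Applied to functions of $V$, the last inequality is a Poincaré inequality for the law of $V$, with constant $C\Lambda$.

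A Poincaré inequality with constant $A$ implies $\Pr(V>\langle V\rangle+t)\le Ce^{-\varepsilon t/\sqrt A}$ [20]. Choosing $t=C\Lambda^{3/2}$ and summing over $N$ intervals gives
$$\Pr\big(\text{some unit interval holds more than }C\Lambda^3\text{ particles}\big)\le N^{-10}.\tag{20}$$

### 4.2 Exponential moments

Fix $x$ with $1\le|x|\le N/2$. Let $q_m=2^{-m}$ for $0\le m\le m_*$, where $m_*\le C\Lambda$ is the last index with $q_m\ge2\pi/N$. Define
$$f_m(z)=\frac vN\sum_{q_m/2<k\le q_m}\frac{\cos k(z-x)-\cos kz}{k},\qquad X_m=X(f_m),\qquad\sigma_m=\sigma(f_m).$$
Direct calculation gives
$$\sigma_m^2=f_m(x)=-f_m(0)=\frac vN\sum_{q_m/2<k\le q_m}\frac{1-\cos kx}k\le C.\tag{21}$$
Summing by parts over $k>1/|x|$, and using $v/2\pi=2\eta$, we get
$$\sum_{n>m}\sigma_n^2\ge2\eta\ln(q_m|x|)-C .\tag{22}$$

The function $u$ associated with $f_m$ is
$$u_m(z)=\frac1N\sum_{q_m/2<k\le q_m}\frac{\sin kz-\sin k(z-x)}k .$$
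It takes the same value at $0$ and at $x$. Put $\tilde u_m=u_m-u_m(0)$, let $d(z)$ be the distance from $z$ to $\{0,x\}$ on the ring, and set $b=1/(1+d)$. Then
$$|\tilde u_m|\le C\min(1,q_md),\qquad|f_n'|\le C\min(q_n,b),$$
where the bound by $b$ comes from summing a geometric series. Distinct $f_n$ have disjoint frequencies. With (16) we obtain, for $n\le m$,
$$\langle X(\tilde u_mf_n')\rangle=\sigma_m^2\mathbf 1_{n=m},\qquad\operatorname{Var}X(\tilde u_mf_n')\le Cq_m .\tag{23}$$

We add the $X_m$ with a smooth cutoff at each step. Put $\beta_m=\sqrt{q_m}$ and
$$T_m(z)=\ln\frac{e^z+\beta_m}{1+\beta_me^z},\qquad\phi_{-1}=0,\qquad\phi_m(z_0,\dots,z_m)=T_m(\phi_{m-1}+z_m).$$
Each $T_m$ is odd, with $0\le T_m'\le1$ and $e^{T_m}\le1/\beta_m$. So $\phi_m$ is odd and its partial derivatives lie in $[0,1]$. Set
$$\Phi_m=\phi_m(X_0-\sigma_0^2,\dots,X_m-\sigma_m^2),\qquad A_m=\langle e^{\Phi_m}\rangle^{1/2}.$$

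To compare $A_m$ with $A_{m-1}$, write $\beta=\beta_m$ and $h(z)=e^z/(1+\beta e^z)$. This function satisfies $|h''|\le h'\le h\le1/\beta$ and $e^{T_m}\le h+\beta$. For $0\le t\le1$ let
$$Y_t=\Phi_{m-1}+tX_m-\tfrac12(1+t^2)\sigma_m^2,\qquad\Theta(t)=\langle h(Y_t)\rangle .$$
Then $\Theta(0)\le e^{-\sigma_m^2/2}A_{m-1}^2$ and $A_m^2\le\Theta(1)+\beta$.

We have $\partial_jY_t=\sum_{n\le m}\alpha_nf_n'(x_j)$, where $\alpha_m=t$ and the other $\alpha_n\in[0,1]$ depend on the configuration. Apply (17) with $f_m$, $\tilde u_m$ and $U=h'(Y_t)$:
$$\Theta'=t\sigma_m^2\langle h''-h'\rangle+\sum_{n\le m}\Big\langle h''\alpha_n\big[X(\tilde u_mf_n')-\sigma_m^2\mathbf 1_{n=m}\big]\Big\rangle+\mathcal E\big(R,h'(Y_t)\big).$$

The first term is nonpositive. Since $\langle h^2\rangle\le\Theta/\beta$, Eq. (23) bounds the second by $C\Lambda\sqrt{\beta\Theta}$.

For the third term, $|\partial_jh'(Y_t)|\le C\Lambda\,h\,b(x_j)$ and $\int b\le C\Lambda$. The Cauchy–Schwarz inequality and (19) bound it by
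$$C\Lambda\,(q_m\Lambda^2)^{1/2}\,\langle h^2X(b)\rangle^{1/2}.$$
Outside the event in (20) we have $X(b)\le C\Lambda^4$, and always $h^2X(b)\le N^2$. So $\langle h^2X(b)\rangle\le C\Lambda^4\Theta/\beta+N^{-8}$.

Altogether, $\Theta'\le C\Lambda^4\sqrt\beta\,\sqrt{\Theta+\beta}$. Integrating gives
$$A_m\le e^{-\sigma_m^2/4}A_{m-1}+C\Lambda^4q_m^{1/4}.$$
We iterate from $A_{-1}=1$ and use (22):
$$A_{m_*}\le C\Lambda^4|x|^{-\eta/2}\sum_{m\ge0}q_m^{1/4-\eta/2}\le C\Lambda^4|x|^{-\eta/2}.\tag{24}$$
The series converges because $\eta<1/2$, which holds at every finite coupling. The same proof applies with every $X_m$ replaced by $-X_m$.

### 4.3 The one-body density matrix

Let $\mathbf y$ denote $N-1$ coordinates. Let $\phi(\mathbf y)$ be $\phi_{m_*}$ evaluated at $z_m=\sum_if_m(y_i)$. By translation invariance,
$$g_1(x)=N\int_0^1ds\int\Psi(x+s,\mathbf y)\,\Psi(s,\mathbf y)\,d\mathbf y .$$
The Cauchy–Schwarz inequality gives
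$$g_1(x)^2\le\Big[N\int_0^1ds\int\Psi(x+s,\mathbf y)^2e^{\phi(\mathbf y)}d\mathbf y\Big]\Big[N\int_0^1ds\int\Psi(s,\mathbf y)^2e^{-\phi(\mathbf y)}d\mathbf y\Big].$$

In the first bracket, (21) gives $z_m=X_m-f_m(x+s)=X_m-\sigma_m^2+O(q_m)$. Hence $\phi(\mathbf y)\le\Phi_{m_*}+C$. The bracket is then at most $C\langle n_xe^{\Phi_{m_*}}\rangle$, where $n_x$ counts the particles in $[x,x+1]$. By (20), (24) and $e^{\Phi_{m_*}}\le\sqrt N$, it is at most $C\Lambda^{11}|x|^{-\eta}$.

In the second bracket, $-z_m=-X_m-\sigma_m^2+O(q_m)$. Since $\phi_{m_*}$ is odd, the same bound holds. Therefore
$$g_1(x)\le C\Lambda^{11}|x|^{-\eta}.$$
Integrating over the ring, with $g_1\le1$ for $|x|<1$, completes the proof of (C).

## 5. Comparison of results

The table lists the two quantities for which [2] found the field Gaussian to fail. The last row holds at every $0<\gamma<\infty$.

| | Excitation energy at small $k>0$ | Occupation $N_0$ |
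|---|---|---|
| Gaussian in the field [2] | gapped | proportional to $N$ |
| Perturbation theory [1,2] | $2\sqrt\gamma\,k$ | assumed proportional to $N$ |
| Gaussian in the density [4] | $vk$ | $N^{1-\eta}$ |
| Exact, by (A) and (C) | $vk\,[1+O(k\ln N)]$ | between $\varepsilon N^{1-\eta}$ and $CN^{1-\eta}\ln^{11}N$ |

The condensed Gaussian solution overestimates $N_0$ by a factor $N^{\eta+o(1)}$, however weak the coupling. The perturbative velocity cannot hold at strong coupling, since $v=2\pi/K<2\pi$. The density Gaussian has neither defect. By (B) it also gives the full joint distribution of density fluctuations on all wavelengths much longer than $\ln N$.

## 6. Conclusion

For the contact Bose gas, a Gaussian approximation in the density is asymptotically exact at long wavelengths for all finite couplings. In particular the ground state has no condensate, and
$$\lim_{N\to\infty}\frac{\ln N_0}{\ln N}=1-\frac1{2K}.$$
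The proof does not sum the form-factor series. Convexity in the quantum numbers bounds every excitation energy from below, and the single particle-hole states nearly exhaust the $f$-sum rule, so the remaining states carry little weight.

The results have three limits. The approximation takes $v$ from the exact solution and gives no new estimate of the ground-state energy. The constants are not claimed to be uniform as $\gamma\to0$ or $\gamma\to\infty$. Finally, the logarithms confine the bounds to distances beyond a power of $\ln N$, so the limit $N\to\infty$ at fixed distance and the prefactor of $N_0$ are not obtained.

## References

1. E. H. Lieb and W. Liniger, Phys. Rev. **130**, 1605 (1963); E. H. Lieb, ibid., 1616.
2. P. R. I. Tommasini, P. L. Natti, E. R. Takano Natti, A. F. R. de Toledo Piza and C.-Y. Lin, arXiv:quant-ph/9702045.
3. *The improved Gaussian approximation calculation of Bogoliubov mode in one dimensional bosonic gas*, arXiv:1202.5355; Y. Zhang, X. Ye, Z. Zhou and Z. Liang, arXiv:2611.36819.
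4. L. Reatto and G. V. Chester, Phys. Rev. **155**, 88 (1967); F. D. M. Haldane, Phys. Rev. Lett. **47**, 1840 (1981).
5. A. Lenard, J. Math. Phys. **5**, 930 (1964); T. Claeys and I. Krasovsky, Duke Math. J. **164**, 2897 (2015).
6. L. Pitaevskii and S. Stringari, J. Low Temp. Phys. **85**, 377 (1991).
7. N. A. Slavnov, Theor. Math. Phys. **82**, 273 (1990); see also J.-S. Caux and P. Calabrese, Phys. Rev. A **74**, 031605 (2006).
8. J.-S. Caux, P. Calabrese and N. A. Slavnov, arXiv:cond-mat/0611321.
9. K. K. Kozlowski, arXiv:1105.1052.
10. A. Shashi, M. Panfil, J.-S. Caux and A. Imambekov, arXiv:1010.2268.
11. N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, J. Stat. Mech. P12010 (2011); K. K. Kozlowski, Ann. Henri Poincaré **16**, 437 (2015).
12. G. Benfatto, P. Falco and V. Mastropietro, Commun. Math. Phys. **330**, 153 (2014).
13. H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, arXiv:2603.06268; OpenAI, *The Gaussian free field limit of the balanced six-vertex model with variance multiplier 1/arcsin(c/2)*, preprint (2026).
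14. R. P. Feynman, Phys. Rev. **94**, 262 (1954).
15. J. De Nardis and M. Panfil, arXiv:1611.00194.
16. G. Lambert, M. Ledoux and C. Webb, Ann. Probab. **47**, 2619 (2019).
17. O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977).
18. C. N. Yang and C. P. Yang, J. Math. Phys. **10**, 1115 (1969).
19. T. C. Dorlas, Commun. Math. Phys. **154**, 347 (1993).
20. M. Gromov and V. D. Milman, Amer. J. Math. **105**, 843 (1983); M. Ledoux, *The Concentration of Measure Phenomenon* (AMS, 2001), Ch. 3.
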